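# Long-time behaviour of volume-preserving curvature flow in every dimension and for every anisotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every flat solution of volume-preserving anisotropic mean curvature flow approaches a finite union of equal Wulff shapes, up to translations of the shapes. If the shapes do not touch asymptotically, the flow converges exponentially fast to a fixed union. The dimension, the convex surface tension, the mobility and the bounded initial set are arbitrary, so crystalline flows are included. For general initial data, such results were known only in the plane and for the isotropic flow in $\mathbb R^3$. The proof rests on two new static results: an Alexandrov compactness theorem under $L^1$ control of the mean curvature, and a sharp Łojasiewicz inequality at an arbitrary Wulff shape.

## 1. Results

Throughout, $n\ge2$ and $m=n-1$. An *anisotropy* is a convex, positively 1-homogeneous function $\phi$ on $\mathbb R^n$ that is positive off the origin. It need not be even, smooth or strictly convex. Its Wulff shape and perimeter are
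$$W=\{x: x\cdot\nu\le\phi(\nu)\ \forall\nu\},\qquad P(E)=\int_{\partial^*E}\phi(\nu)\,d\mathcal H^m .$$
We write $\rho$ for the gauge of $W$, $dP=\phi(\nu)\,d\mathcal H^m$, and $\operatorname{Per}$ for Euclidean perimeter. Recall that $P(W)=n|W|$. Surface integrals are taken against $\mathcal H^m$ unless another measure is shown.

Fix a volume $v>0$ and define $r_N$ by $N|r_NW|=v$. An *$N$-configuration* $U$ is a family of $N$ translates $x_i+r_NW$ with disjoint interiors. We also write $U$ for their union, and $\Sigma(U)$ for the union of their boundaries. The *separation* of $U$ is the least distance between two of the shapes, and is $+\infty$ if $N=1$. Put
$$P_N=N\,P(r_NW)=N^{1/n}P_1 .$$
A set $E$ is *$\sigma$-close* to $U$ if, up to null sets,
$$\bigcup_i\big(x_i+(r_N-\sigma)W\big)\subset E\subset\bigcup_i\big(x_i+(r_N+\sigma)W\big).$$

### 1.1 The flow

Let $\psi$ be a second anisotropy, the mobility, with polar $\psi^\circ$. The volume-preserving flow has normal velocity $\psi(\nu)(\lambda(t)-H^\phi)$. We use its flat solutions [ATW, MSS, KK, Kim], defined as follows.

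Let $E_0$ be a bounded set of finite perimeter with $|E_0|=v$, and let
$$\operatorname{sd}_F(x)=\inf_{y\in F}\psi^\circ(x-y)-\inf_{y\notin F}\psi^\circ(y-x).$$
Given $\tau>0$, set $E^\tau_0=E_0$ and let $E^\tau_k$ be any minimizer of
$$G\mapsto P(G)+\frac1\tau\int_G\operatorname{sd}_{E^\tau_{k-1}}dx+\frac1{\sqrt\tau}\big||G|-v\big| .\tag{1.1}$$
Put $E^\tau(t)=E^\tau_{\lfloor t/\tau\rfloor}$. A *flat flow* is a family $E(t)$ such that $E^{\tau_j}(t)\to E(t)$ in $L^1$ for all $t$, for some sequence $\tau_j\to0$.

**Theorem 1.** For all $n,\phi,\psi,E_0$, flat flows exist. For each flat flow there is an $N$ with $P_N\le P(E_0)$ such that the following hold.

**(a)** There are $N$-configurations $U(t)$ and numbers $\sigma(t)\to0$ such that $E(t)$ is $\sigma(t)$-close to $U(t)$ for large $t$.

**(b)** Suppose the separation of $U(t)$ does not tend to $0$. Then there are $c,C>0$ and a fixed $N$-configuration $U_\infty$ of positive separation such that, for large $t$,
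$$E(t)\text{ is }Ce^{-ct}\text{-close to }U_\infty,\qquad |P(E(t))-P_N|\le Ce^{-ct}.$$

In particular, if $P(E_0)<2^{1/n}P_1$, every flat flow converges exponentially to a single Wulff shape.

**Previous results.** Convex initial sets were treated in all dimensions in [Hui, And, BCCN]. For general data, the following was known.

* In the plane, exponential convergence is due to Julin, Morini, Ponsiglione and Spadaro [JMPS] in the isotropic case, and to Kim and Kwon [KK] for smooth elliptic norms. Kim [Kim] proved it for crystalline $\phi$ satisfying an angle condition. His paper is our starting point.
* For the isotropic flow in $\mathbb R^3$, (a) is due to Julin and Niinikoski [JN], and (b) to Julin, Morini, Oronzio and Spadaro [JMOS]. Eventual regularity is proved in [AJJ].
* For the isotropic scheme with a fixed time step, convergence holds in all dimensions [MPS].

To my knowledge, Theorem 1 is new for the isotropic flow when $n\ge4$, and for anisotropic flows, smooth or crystalline, when $n\ge3$. The three-dimensional anisotropic case is posed as an open question in [KK]. Convergence of the crystalline flow is left open in [KKP] even for symmetric data.

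When the separation tends to $0$, we prove (a) but not that the centres converge. The same restriction appears in [JMOS]. The planar papers do cover this case.

### 1.2 Two static theorems

We use a notion of curvature that makes sense for every $\phi$.

**Definition.** Let $E$ be a compact set of finite perimeter with $|\partial E|=0$. A continuous function $H$ on $\mathbb R^n$ is a *curvature* of $E$ if there is a modulus $\omega$, with $\omega(0+)=0$, such that
$$P(G)-P(E)\ge\int H(\chi_G-\chi_E)\,dx-\omega(s)|G\Delta E|\tag{1.2}$$
whenever $G\Delta E$ lies within distance $s$ of $\partial E$.

If $\phi$ and $\partial E$ are $C^2$, any continuous extension of the classical $\phi$-mean curvature qualifies. To see this, apply the divergence theorem to $\nabla\phi(\nabla d)$, where $d$ is the Euclidean signed distance to $E$. For arbitrary $\phi$, the minimizers of (1.1) have a curvature (Lemma 5.1).

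**Theorem 2 (Alexandrov compactness in $L^1$).** Let $\phi_k$ be anisotropies converging uniformly on the unit sphere to an anisotropy $\phi$. Let $E_k$ have curvature $H_k$ with respect to $\phi_k$. Suppose that $|E_k|\to v>0$, that $\sup_k\operatorname{Per}(E_k)<\infty$, and that
$$\int_{\partial^*E_k}|H_k-\lambda_k|\to0$$
for some constants $\lambda_k$. Then, along a subsequence, there are $N$ and $N$-configurations $U_k$ with $\lambda_k\to m/r_N$ and $|E_k\Delta U_k|\to0$.

Moreover, for each $s>0$ the $s$-neighbourhood $\Sigma_k^s$ of $\Sigma(U_k)$ satisfies
$$P_{\phi_k}(E_k;\Sigma^s_k)\to P_N,\qquad \sup_x\operatorname{Per}\big(E_k;B_1(x)\setminus\Sigma_k^s\big)\to0.\tag{1.3}$$

Earlier compactness theorems assume convergence of the curvature in the critical space $L^{n-1}$ [JN, San], or in $L^2$ together with uniform mean convexity [DMMN], or convergence of the perimeters [DM]. Theorem 2 answers Santilli's problem (BP) in [San] for $C^2$ sets of bounded perimeter and every $p\ge1$. It fails for $p<1$, as one sees by smoothing the edge of a spherical lens.

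**Theorem 3 (Łojasiewicz inequality).** Suppose $L^{-1}\le\phi\le L$ on the unit sphere. There are $\sigma_0,C>0$, depending only on $n$ and $L$, with the following property. If $E$ has curvature $H$, $|E|=|W|$, and $(1-\sigma_0)W\subset E\subset(1+\sigma_0)W$, then for every $\lambda\in\mathbb R$
$$P(E)-P(W)+\min_x|E\Delta(x+W)|^2\le C\int_{\partial^*E}(H-\lambda)^2\,dP .$$

Ellipsoids close to the ball show that the exponent is sharp. In the isotropic case, such inequalities are proved in [JMOS] for $n=3$, and by Figalli and Zhang [FZ] for sets of small excess in all dimensions. The sharp anisotropic estimates of [GP] depend on ellipticity and on $C^{1,1}$ bounds for the boundary.

Combining Theorem 2 with [FZ] also extends the global inequality of [JMOS] to every dimension.

**Corollary 4.** Let $E\subset\mathbb R^n$ be a bounded $C^2$ set with $|E|=|B_1|$ and $\operatorname{Per}(E)\le2^{1/n}\operatorname{Per}(B_1)-\delta$, where $\delta>0$. Then its Euclidean mean curvature satisfies, for every $\lambda$,
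$$\operatorname{Per}(E)-\operatorname{Per}(B_1)\le C(n,\delta)\,\|H-\lambda\|^2_{L^2(\partial E)}.$$

### 1.3 Method

The flow controls $H-\lambda$ only in $L^2$. For $n\ge4$ this allows many tiny holes, and these destroy the inner parallel sets used in the Montiel–Ros argument [MR, DM, DKS, JN, San]. We instead erode the set along *paths*. This costs only the $L^1$ norm of the curvature error (Lemma 2.1), and the parallel sets are recovered after passing to the limit.

For nonsmooth $\phi$ there is no linearized operator. In Theorem 3 we replace its spectral gap by a different argument: we apply the stability theorem of Figalli, Maggi and Pratelli [FMP] to a small inner parallel set, and return to the original scale by Brunn–Minkowski.

We also borrow several devices:

* the excess of [FJ];
* selection by penalization [CL];
* the fact that one-sided minimality forces convergence of perimeters [DL];
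* the idea of parabolic contact-set estimates [Tso];
* the passage from a Łojasiewicz inequality to exponential decay [JMPS].

## 2. Tools

### 2.1 First variation

Let $E$ have curvature $H$, let $X$ be a smooth vector field, and let $\zeta$ be continuous. For $G_t=(I+tX)(E)$ we have
$$P(G_t)=\int_{\partial^*E}\phi\big(\nu+t(\operatorname{div}X\,\nu-DX^T\nu)\big)+O(t^2).$$
Using (1.2) for both signs of $t$ gives
$$\Big|\int_{\partial^*E}H\,X\cdot\nu-m\int_{\partial^*E}\zeta\,dP\Big|\le C\int_{\partial^*E}|DX-\zeta I| .\tag{2.1}$$
In particular,
$$mP(E)=\int_{\partial^*E}H\,x\cdot\nu.\tag{2.2}$$

### 2.2 Erosion

**Lemma 2.1.** Let $E$ have curvature $H$. Let either $T_tx=x+tw$ and $a=0$, or $T_tx=e^tx$ and $a=1$. Fix $t_*>0$ and put
$$D=\{x:T_tx\in E\text{ for }0\le t\le t_*\}.$$
For $x\in E\setminus D$, let $t(x)=\inf\{t>0:T_tx\notin E\}$ and $y(x)=T_{t(x)}x$. Then every $F\subset E$ of finite perimeter satisfies
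$$P(F\cap D)\le P(F)-\int_{F\setminus D}e^{at(x)}H(y(x))\,dx .$$

*Proof.* Let $h=2^{-j}t_*$ and $F_i=\{x\in F:T_{lh}x\in E\text{ for }0\le l\le i\}$. The set $G=T_{(i+1)h}F_i$ is contained in $T_hE$, so $G\setminus E$ lies within $Ch$ of $\partial E$. By submodularity and (1.2),
$$P(G\cap E)\le P(G)+P(E)-P(G\cup E)\le P(G)-\int_{G\setminus E}\big(H-\omega(Ch)\big)\,dx.$$
Since $G\cap E=T_{(i+1)h}F_{i+1}$, this says
$$P(F_{i+1})\le P(F_i)-e^{a(i+1)h}\int_{F_i\setminus F_{i+1}}\big(H(T_{(i+1)h}x)-\omega(Ch)\big)\,dx .$$

Sum over $0\le i<2^j$ and let $j\to\infty$. Because $E$ is closed, the sets $F_{2^j}$ decrease to $F\cap D$. For the same reason, the first dyadic exit time of each $x\in F\setminus D$ converges to $t(x)$. Lower semicontinuity and dominated convergence finish the proof. ∎

We need two consequences. Recall the slicing theorem for sets of finite perimeter: almost every line in a given direction, and almost every ray from a given interior point, meets $E$ in finitely many intervals up to a null set, and these intervals end on $\partial^*E$. Since $E$ is closed, $y(x)\in\partial^*E$ for almost every $x$.

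**Paths.** For a polygonal path $\Gamma$ starting at $0$, put $E^\Gamma=\{x:x+\Gamma\subset E\}$. Then, for $F\subset E$ and $\lambda\in\mathbb R$,
$$P(F\cap E^\Gamma)+\lambda|F\setminus E^\Gamma|\le P(F)+\operatorname{length}(\Gamma)\int_{\partial^*E}|H-\lambda| .\tag{2.3}$$
For $\Gamma=[0,w]$, the points with a given exit point fill a length at most $|w|$ of their line. So (2.3) follows from Lemma 2.1 and the area formula. Since $(F\cap E^{[0,w]})+w\subset E$, we can iterate along the segments of a general path.

**Visible sets.** For $p\in\operatorname{int}E$, put $S=\{x:[p,x]\subset E\}$. Let $y(x)$ be the last point of $S$ on the ray from $p$ through $x$. Every bounded $G$ of finite perimeter satisfies
$$P(G\cap S)\le P(G)-\int_{G\setminus S}\frac{|y(x)-p|}{|x-p|}\,H(y(x))\,dx .\tag{2.4}$$
Indeed, take $p=0$, apply Lemma 2.1 to $e^{-t_*}G\subset E$ with $t_*$ large, and scale back.

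### 2.3 Density and normal rays

**Lemma 2.2.** There is $\eta=\eta(n,L)>0$ with the following property. If $P(G\cap A)\le P(G)$ for all balls $G\subset B_r(x)$, and $|B_r(x)\setminus A|\le\eta r^n$, then $|B_{r/2}(x)\setminus A|=0$.

*Proof.* Let $u(s)=|B_s(x)\setminus A|$. The hypothesis gives $\operatorname{Per}(A;B_s(x))\le Cu'(s)$ for almost every $s$. By the isoperimetric inequality, $u^{m/n}\le Cu'$. If $u(r/2)>0$, integration gives $u(r)\ge cr^n$. ∎

Call $\phi$ *elliptic* if it is smooth off the origin and $D^2(\phi^2)>0$ there. Every anisotropy is a limit of elliptic ones.

A set $F$ is an *almost-minimizer* if $P(F)\le P(G)+\Lambda|F\Delta G|$ whenever $F\Delta G$ has small diameter. We normalize such sets so that $\partial F$ is the support of the perimeter measure. We use the following standard facts [Alm, Bom, SS, DPM].

* Almost-minimizers satisfy volume and perimeter density estimates that do not depend on ellipticity. For uniform almost-minimizers, $L^1$ convergence therefore implies local Hausdorff convergence of the boundaries.
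* If $\phi$ is elliptic, then blow-ups are minimizers and $\mathcal H^m(\partial F\setminus\partial^*F)=0$. Near a point where some blow-up is a half-space, $\partial F$ is $C^{1,\alpha}$. It is $C^2$ there if its mean curvature is Lipschitz.

**Lemma 2.3.** Let $\phi$ be elliptic. Let $F$ be an open almost-minimizer with compact boundary, whose mean curvature $H$ is the restriction of a Lipschitz function. Put
$$d(x)=\min_{y\notin F}\rho(y-x),\qquad z=\nabla\phi(\nu),\qquad \ell(y)=\sup\{t:d(y-tz(y))=t\}.$$
If $x\in F$ and $y$ attains $d(x)$, then $y\in\partial^*F$, $x=y-d(x)z(y)$, and $d(x)H(y)\le m$. For every Borel set $Z\subset\{(y,t):y\in\partial^*F,\ 0<t\le\ell(y)\}$,
$$\big|\{y-tz(y):(y,t)\in Z\}\big|\le\iint_Z\Big(1-\frac{tH(y)}m\Big)^m dt\,dP(y).\tag{2.5}$$

*Proof.* We first show that $y$ is a regular point. A smooth Wulff shape touches $\partial F$ at $y$ from inside. So, in suitable coordinates, a blow-up $F_\infty$ at $y$ is an open minimizer that contains $\{x_n<0\}$, with $0\in\partial F_\infty$.

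The lower envelope of $F_\infty^c$ is a nonnegative viscosity supersolution of the $\phi$-minimal graph equation. Otherwise, adding to $F_\infty$ a small piece of the subgraph of a test function would decrease the perimeter. This envelope vanishes at $0$. The strong maximum principle gives $\Pi:=\{x_n=0\}\subset\partial F_\infty$.

Almost every point of $\Pi$ is regular, and near such a point $F_\infty$ is the lower half-space. Hence the perimeter measure of $F_\infty$ is the sum of those of $\{x_n<0\}$ and of $F'=F_\infty\cap\{x_n>0\}$. It follows that removing a bounded piece from $F'$ cannot decrease its perimeter.

If $0\in\overline{F'}$, the same maximum principle, applied to the lower envelope of $\overline{F'}$ and to $\phi(-\cdot)$, would give $\Pi\subset\overline{F'}$. This is false at regular points. So $F_\infty$ is a half-space near $0$, and $y$ is regular.

The rest is the Montiel–Ros computation. Tangency gives $x=y-d(x)z(y)$. For $t\le\ell(y)$, comparison with the touching Wulff shape shows that the anisotropic principal curvatures satisfy $1-t\kappa_i\ge0$. The Jacobian of $(y,t)\mapsto y-tz(y)$ is $\phi(\nu)\prod_i(1-t\kappa_i)$. The arithmetic–geometric mean inequality and the area formula give (2.5). ∎

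## 3. Proof of Theorem 2

Let $\mu_k$ be the $\phi_k$-perimeter measure of $E_k$. Since $\phi_k/\phi\to1$ uniformly, we may replace $P_{\phi_k}$ by $P$ in limits of bounded perimeters.

Suppose that, after translations and along a subsequence, $E_k\to E$ in $L^1_{\rm loc}$ and $\mu_k\rightharpoonup\mu$. Apply (2.1) with $X=\zeta x$, where $\zeta$ is a cutoff between $B_R$ and $B_{2R}$. If $|E|>0$, then $\int_E\operatorname{div}X>0$ for large $R$, so $\lambda_k$ is bounded. Whenever $\lambda_k\to\lambda$, letting $k\to\infty$ and then $R\to\infty$ gives
$$m\,\mu(\mathbb R^n)=n\lambda|E|.\tag{3.1}$$
In particular, $|E|>0$ implies $\lambda>0$.

**Proposition 3.1.** If $|E|>0$, then $E$ is, up to a null set, a finite union of translates of $(m/\lambda)W$ with disjoint interiors. The measure $\mu$ is concentrated on the union of their boundaries.

*Proof.* Rescale so that $\lambda=m$. Then $\mu(\mathbb R^n)=n|E|$. By (2.3) with $F=E_k$, we may pass to a subsequence along which $E_k^\Gamma\to A_\Gamma$ in $L^1_{\rm loc}$ for every path $\Gamma$ with rational vertices.

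Let $\Omega$ be the union of all open balls $B$ for which there are sets $Y_k$ with
$$B\setminus E_k\subset Y_k,\qquad |Y_k|+\operatorname{Per}(Y_k)\to0 .$$
By taking finite unions, we obtain such sets $Y_k$ for every compact subset of $\Omega$. We will use the following criterion.

**(C)** If $B$ is an open ball, $F_k\subset E_k$, $F_k\to B$ in $L^1$, and $\limsup P(F_k)\le P(B)$, then $B\subset\Omega$.

Indeed, lower semicontinuity near $\partial B$ shows that the perimeter of $F_k$ tends to zero on compact subsets of $B$. For a ball $B'\Subset B$, take $Y_k=B_k''\setminus F_k$, where $B_k''$ is an intermediate ball chosen by the coarea formula.

**Step 1: $|\Omega\Delta E|=0$.** Clearly $|\Omega\setminus E|=0$. Almost every $x\in E$ is a density point of $E$ with $\mu(\overline{B_r(x)})=O(r^n)$. Fix such a point and a small ball $B=B_r(x)$.

For $p\in B\cap\operatorname{int}E_k$, let $S$ be the part of $E_k$ visible from $p$. For Borel $g\ge0$, the area formula gives
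$$\int_{B\setminus S}g(y(x'))\,dx'\le Cr^n\int_{\partial^*E_k\cap B}\frac{g(y)}{|y-p|^m}.$$
For large $k$ the admissible points $p$ fill half of $B$. So the average of the right side over $p$ is at most $Cr\int_{\partial^*E_k\cap B}g$.

Apply this to $g=1$ and to $g=|H_k-\lambda_k|$. By (2.4) and $\lambda_k>0$, we can choose $p_k$ so that the visible sets satisfy
$$|B\setminus S_k|\le Cr\mu_k(B),\qquad P(G\cap S_k)\le P(G)+o(1)\quad\text{for every ball }G\subset B .$$
The choice $G=B$ gives compactness in $L^1(B)$. If $r$ is small, Lemma 2.2 shows that every limit of $S_k\cap B$ contains $B_{r/2}(x)$. Now (C), applied to $S_k\cap B_{r/2}(x)$, gives $x\in\Omega$.

**Step 2: parallel sets.** For $t>0$, let $\Omega_t=\{x:x+tW\subset\Omega\}$. This set is open. It is relatively compact in $\Omega$, because $|\Omega|<\infty$.

Choose rational paths $\Gamma_1\subset\Gamma_2\subset\cdots\subset tW$ whose union is dense in $tW$, and let $A=\bigcap_jA_{\Gamma_j}$. Suppose $F_k\subset E_k$ are uniformly bounded and converge to $F$. Letting $k\to\infty$ and then $j\to\infty$ in (2.3) gives
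$$P(F\cap A)+m|F\setminus A|\le\liminf_kP(F_k).\tag{3.2}$$
For $G\Subset\Omega$ we may take $F_k=G\setminus Y_k$. Hence
$$P(G\cap A)+m|G\setminus A|\le P(G).\tag{3.3}$$

We claim that $A=\Omega_t$ up to a null set.

First let $K\subset\Omega_t$ be compact, and take sets $Y_k$ for $K+tW$. If $x\in K\setminus E_k^{\Gamma_j}$, then $x+\Gamma_j$ meets $Y_k$ in positive length, since $E_k$ is closed. By slicing, the set of such $x$ has measure at most $C_j(|Y_k|+\operatorname{Per}(Y_k))\to0$. So $|\Omega_t\setminus A|=0$.

Conversely, by Step 1, (3.3) and Lemma 2.2, almost every $x\in A$ is the centre of a ball $B\Subset\Omega$ with $|B\setminus A|=0$. Fix $j$ and take sets $Y_k$ for $\overline B$. The sets $F_k=(B\setminus Y_k)\cap E_k^{\Gamma_j}$ converge to $B$, and $\limsup P(F_k)\le P(B)$ by (2.3). Also $F_k+w\subset E_k$ for every $w\in\Gamma_j$. So (C) gives $B+\Gamma_j\subset\Omega$. By density, $x+tW\subset\Omega$. This proves the claim.

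Now let $\zeta\in C_c^1(\mathbb R^n;[0,1])$ equal $1$ on $\Omega_t$. Let $K\subset\Omega$ be compact, with associated sets $Y_k$. Use (3.2), along a subsequence, with $F_k=(E_k\cap\{\zeta>s_k\})\setminus Y_k$, where $s_k\in(0,1)$ is chosen by the coarea formula. We get
$$P(\Omega_t)\le\mu(\operatorname{spt}\zeta\setminus\operatorname{int}K)+C\int_E|\nabla\zeta|\,dx .\tag{3.4}$$
Sending the cutoff to infinity gives $P(\Omega_t)\le n|\Omega|$.

**Step 3: regularization.** Fix small $s,\gamma>0$. Choose a smooth function $g\ge m-\gamma$ such that $g=m-\gamma$ outside $\Omega_s$, and $g\ge1/\gamma$ on all of $\Omega_s$ except a set of measure at most $\gamma$.

Minimize $P(F)-\int_Fg$ over $F\subset\Omega_{s/2}$. By (3.3), intersecting $F$ with $\Omega_s$ lowers this functional by at least $\gamma|F\setminus\Omega_s|$. So every minimizer lies in $\Omega_s$. Comparison with $\Omega_s$ then gives
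$$P(F)+\int_{\Omega_s\setminus F}g\,dx\le n|\Omega|,\qquad\text{hence}\qquad|\Omega_s\setminus F|\le C\gamma .$$

Solve the same problem for elliptic anisotropies tending to $\phi$. Along a subsequence, the solutions converge in volume and perimeter to such a minimizer. They satisfy uniform lower volume density estimates, because removing a ball is admissible. So they are eventually compactly contained in $\Omega_{s/2}$, and they are almost-minimizers with mean curvature $g$. Since $g>0$, they also satisfy the first hypothesis of Lemma 2.2 in $\Omega_{s/2}$.

Let $s,\gamma\to0$ diagonally. We obtain elliptic anisotropies $\tilde\phi_j\to\phi$, numbers $a_j\to1$, and open almost-minimizers $F_j\subset\Omega$ with
$$H_{F_j}\ge m/a_j,\qquad|\Omega\setminus F_j|\to0,\qquad\limsup_jP_{\tilde\phi_j}(F_j)\le n|\Omega| .$$
By Lemma 2.2, each compact subset of $\Omega$ lies in $F_j$ for large $j$.

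**Step 4: rigidity.** Apply Lemma 2.3 to $F_j$, with distance $d_j$ and ray length $\ell_j\le a_j$. For $0<t<1$,
$$|\{d_j>t\}|\le P_{\tilde\phi_j}(F_j)\int_t^{a_j}(1-u/a_j)^m\,du .$$
Every compact subset of $\Omega_t$ eventually lies in $\{d_j>t\}$. Therefore
$$|\Omega_t|\le(1-t)^n|\Omega| .\tag{3.5}$$

Let $b_j$ be the perimeter measure of $\{\ell_j\le t\}$. Again by (2.5),
$$|F_j|\le\frac{a_j}nP_{\tilde\phi_j}(F_j)-b_j\int_t^{a_j}(1-u/a_j)^m\,du .$$
So $b_j\to0$, and the rays of length at most $t$ cover a volume $o(1)$. The rest of $F_j$ lies in $\{d_j\ge t\}+tW_{\tilde\phi_j}$. For $s<t$ and large $j$, this set is contained in $\Omega_s+W$. Hence $\Omega\subset\Omega_s+W$ up to a null set, for every $s<1$.

The compact set $Z=\bigcap_{s<1}\overline{\Omega_s}$ thus satisfies
$$|\Omega\setminus(Z+W)|=0,\qquad Z+\operatorname{int}W\subset\Omega .$$
By (3.5), $|Z+sW|\le s^n|\Omega|$ for $0<s<1$. Letting $s\to0$ shows that $Z$ is finite and $\#Z\,|W|\le|\Omega|$. On the other hand,
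$$|\Omega|\le|Z+W|\le\#Z\,|W| .$$
So equality holds throughout. The translates $z+W$, for $z\in Z$, have disjoint interiors and fill $\Omega$.

Finally, (3.5) now gives $\Omega_t=Z+(1-t)W$ almost everywhere. Hence $P(\Omega_t)\to n|\Omega|=\mu(\mathbb R^n)$ as $t\to0$. In (3.4), take $\zeta=1$ near $Z+W$, with support shrinking to $Z+W$, and let $K$ exhaust $Z+\operatorname{int}W$. This shows that $\mu$ is concentrated on $Z+\partial W$. ∎

*Proof of Theorem 2.* On a unit cube $q$,
$$|E_k\cap q|\le C|E_k\cap q|^{1/n}\big(\operatorname{Per}(E_k;q)+|E_k\cap q|\big).$$
So any family of lattice cubes that carries a definite volume of $E_k$ contains one cube that does. This gives a first nontrivial local limit, and $\lambda_k\to\lambda>0$ along a subsequence.

As long as the limits found have total volume less than $v$, the same observation gives another, along translations diverging from the previous ones. By Proposition 3.1, each limit has volume at least $(m/\lambda)^n|W|$. So the process stops. Translating the limits back defines $U_k$, and $m/\lambda=r_N$.

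The first statement in (1.3) follows from Proposition 3.1 and (3.1). Suppose the second fails along points $x_k$. Then the local limit at $x_k$ has $\mu\ne0$, so it has positive volume by (3.1). It is therefore a translate of one of the limits already found. This contradicts the concentration of $\mu$ on the boundaries of the shapes. ∎

*Proof of Corollary 4.* Put $\operatorname{Exc}(E)=\int_{\partial E}(1-\nu\cdot x/|x|)$. By the divergence theorem,
$$\operatorname{Exc}(E)=\operatorname{Per}(E)-\int_E\frac m{|x|}\,dx\ge\operatorname{Per}(E)-\operatorname{Per}(B_1).$$
The main theorem of [FZ] states that if $\operatorname{Exc}(E)$ is below a dimensional constant, then $\operatorname{Exc}(E-x_0)\le C(n)\|H-\lambda\|_{L^2}^2$ for some $x_0$ and all $\lambda$. So it suffices to show that $\|H_k-\lambda_k\|_{L^2}\to0$ forces $\operatorname{Exc}(E_k)\to0$, after translations and along a subsequence.

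Theorem 2 applies, and the perimeter bound gives $N=1$. The Michael–Simon inequality [MS] gives
$$\operatorname{Per}(E_k;B_1(x))\le C\operatorname{Per}(E_k;B_2(x))^{1/m}\int_{\partial E_k\cap B_2(x)}(1+|H_k|).$$
Sum this over a cover of bounded overlap of the region far from the limiting ball. By (1.3), no perimeter escapes to infinity. Thus $E_k\to B_1$ in volume and perimeter, and the excess tends to zero. ∎

## 4. Proof of Theorem 3

In this section $\lesssim$ hides constants that depend only on $n$ and $L$. After a translation of size $O(\sigma_0)$, we may assume that $\alpha:=|E\Delta W|$ is minimal among translations. Then
$$(1-\sigma)W\subset E\subset(1+\sigma)W,\qquad\sigma=C\sigma_0 .$$

Let $\xi=x/\rho$. This field takes values in $\partial W$, and $\operatorname{div}\xi=m/\rho$. We use polar coordinates $x=s\theta$ with $\theta\in\partial W$. Then $dx=s^m\,ds\,d\theta$, where $d\theta$ is the measure $dP$ on $\partial W$. Define
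$$\mathcal E(G)=\int_{\partial^*G}\big(\phi(\nu)-\xi\cdot\nu\big),\qquad Q(G)=\int_{G\Delta W}|\rho-1|\,dx .$$
The first integrand is nonnegative. By the divergence theorem,
$$\mathcal E(G)=P(G)-P(W)-m(|G|-|W|)+m\int_{G\Delta W}|1-1/\rho|\,dx .\tag{4.1}$$
Write $\mathcal E=\mathcal E(E)$, $Q=Q(E)$ and $\delta=P(E)-P(W)\ge0$. By (4.1), $\mathcal E$ is comparable to $\delta+Q$.

Let $\Theta$ be the set of directions whose ray meets $\partial^*E$ more than once. Almost every such ray contains a boundary point with $\xi\cdot\nu<0$. So the area formula gives
$$\int_\Theta d\theta\lesssim\mathcal E.\tag{4.2}$$

### 4.1 An interpolation inequality

**Lemma 4.1.** For every dyadic $l_0\in(0,1]$,
$$Q\lesssim(l_0+\sigma)\mathcal E+l_0^{-m}\alpha^2 .$$

*Proof.* The proof uses only that $\partial E$ lies in the annulus. All the quantities are continuous in $\phi$, so we may assume that $\rho$ is smooth off the origin. Let
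$$u(\theta)=\int_0^\infty(\chi_E-\chi_W)(s\theta)\,ds .$$
Then $|u|\lesssim\sigma$ and $\|u\|_1\lesssim\alpha$. By (4.2), $Q\lesssim\|u\|_2^2+\sigma^2\mathcal E$.

Cover $\partial W$ by the $2n$ charts of the form $\theta(y)=\xi(y,1)$, with $y\in[-1,1]^m$. In each chart, $d\theta$ is comparable to $dy$. For a dyadic cube $q$ of side $l\le1$, let $\mathcal E_q$ be the part of $\mathcal E$ in the cone over $q$. We claim that
$$a\,|Du|(\operatorname{int}q)\lesssim\mathcal E_q+a^2l^{m-1}\qquad\text{for }0<a\le l.\tag{4.3}$$

The function $y\mapsto\rho(y,1)$ is convex and Lipschitz. Hence the integral of $|\partial_i^2\theta|$ over any segment of $[-2,2]^m$ parallel to $\mathbf e_i$ is bounded. The function
$$w(y)=a\int_{-a}^a|\partial_i^2\theta(y+t\mathbf e_i)|\,dt$$
therefore satisfies $w\lesssim1$ and $\int_qw\,dy\lesssim a^2l^{m-1}$. Since $\theta(y\pm a\mathbf e_i)\cdot\nu\le\phi(\nu)$, Taylor's formula gives
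$$a|\partial_i\theta\cdot\nu|\le\phi(\nu)-\theta\cdot\nu+w .$$

Integrate this over the part of $\partial^*E$ in the cone over $q$. The integral of $|\partial_i\theta\cdot\nu|$ controls $|D_iu|(\operatorname{int}q)$. For the term $w$, write $\phi(\nu)=(\phi(\nu)-\xi\cdot\nu)+\xi\cdot\nu$. On each ray, the terms $\xi\cdot\nu$ contribute an alternating sum of $m$-th powers of radii, which is bounded. So the surface integral of $w$ is $\lesssim\mathcal E_q+\int_qw\,dy$. This proves (4.3).

Let $u_q$ be the mean of $u$ on $q$, and let $o_q$ be the mean of $|u-u_q|$. By (4.3) and Poincaré's inequality,
$$a\,o_q\le C_1\big(l^{1-m}\mathcal E_q+a^2\big).$$
There are two cases.

* If $o_q\le2C_1l$, take $a=o_q/(2C_1)$. This gives $l^mo_q^2\lesssim l\,\mathcal E_q$.
* If $o_q>2C_1l$, take $a=l$. This gives $l^mo_q\lesssim\mathcal E_q$, and hence $\int_q|u-u_q|^2\,dy\lesssim\sigma\mathcal E_q$.

Start from the cubes of side $l_0$. Subdivide cubes of the first kind, and stop at cubes of the second kind. Then $u$ is the orthogonal sum of its initial means, the martingale differences on the subdivided cubes, and the functions $(u-u_q)\chi_q$ on the stopped cubes.

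The martingale difference on $q$ is bounded by $2^mo_q$. Cubes of one generation are disjoint, and so are the stopped cubes. Summing gives
$$\|u\|_2^2\lesssim l_0^{-m}\|u\|_1^2+l_0\mathcal E+\sigma\mathcal E .\qquad∎$$

### 4.2 The height controls the excess

Put $e=H-\lambda$ and $\varepsilon^2=\int e^2\,dP$. Let $S=\{\rho\le R\}$ be the part of $E$ visible from $0$, where $R=R(\theta)$ is extended 0-homogeneously. Put $h=R-1$ and $\hat e(\theta)=e(R\theta)$. Then $\|\hat e\|_2\lesssim\varepsilon$.

On almost every ray outside $\Theta$, the sets $E$ and $S$ agree up to a null set. Using (4.2), $n|S|=\int R^n\,d\theta$ and $|E|=|W|$, we find
$$|E\setminus S|\lesssim\sigma\mathcal E,\qquad\int h^2\,d\theta+\Big|\int h\,d\theta\Big|\lesssim Q+\sigma\mathcal E .\tag{4.4}$$

Consider the functional
$$\Phi(G)=P(G)-\int_G\frac{R(\lambda+\hat e)}\rho\,dx .$$
It satisfies $\Phi(tG)=t^m\Phi(G)$, and (2.4) says that $\Phi(G\cap S)\le\Phi(G)$. Hence
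$$\Phi(G)\ge t^m\Phi(S)\quad\text{whenever }tS\subset G.\tag{4.5}$$
Taking $t=1/2$, first with $G=S$ and then with $G=W$, gives
$$0\le\Phi(S)\le2^m\Phi(W).$$

The inequality $\Phi(W)\ge0$ reads $\int R(\lambda+\hat e)\,d\theta\le mP(W)$. So $\lambda\le C(1+\varepsilon)$, and (2.2) gives $P(E)\lesssim1+\varepsilon^2$. Since $\sigma$ will be a fixed constant, this proves the theorem when $\varepsilon\ge\sigma$.

Assume from now on that $\varepsilon<\sigma$, so that $P(E)\lesssim1$. Changing $\lambda$ by $O(\varepsilon)$ increases $\varepsilon$ by at most a constant factor. We may thus assume
$$\int R\hat e\,d\theta=0,\qquad\varepsilon\lesssim\sigma .$$

Let $V=\partial^*E\cap\{\rho=R\}$ be the visible boundary. For bounded Borel $g$ we have $\int_Vg\,\xi\cdot\nu=\int g(R\theta)R^m\,d\theta$. Therefore
$$P(E;V^c)\le\mathcal E+m\int_{E\setminus S}\frac{dx}\rho\lesssim\mathcal E .$$
It follows that $b:=\int_{\partial^*E}e\,x\cdot\nu$ satisfies
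$$|b|\le\Big|\int\hat e\,(R^n-R)\,d\theta\Big|+C\varepsilon\,P(E;V^c)^{1/2}\lesssim\varepsilon\sqrt{\mathcal E}.$$

Identity (2.2) and the definition of $\Phi(W)$ give
$$(\lambda-m)P(W)=m\delta-b,\qquad m\delta+m\Phi(W)=b-\lambda\int h\,d\theta .$$
Put $\mathcal A=\mathcal E+\varepsilon^2$. We may assume $\mathcal A>0$. Combine these two identities with (4.4) and $\mathcal E\lesssim\delta+Q$. For small $\sigma$ we obtain
$$\Phi(W)+|\lambda-m|\lesssim\mathcal A\lesssim Q+\varepsilon^2\lesssim\sigma^2 .\tag{4.6}$$

### 4.3 Replacement by a set of bounded curvature

Put $\mathcal B=\varepsilon^2+\sigma\mathcal A$. Take elliptic anisotropies $\phi_j\to\phi$, with Wulff shapes $W_j$ and gauges $\rho_j$. Take smooth 0-homogeneous functions $R_j\to R$ in $L^2(d\theta)$ with $|R_j-1|\le\sigma$. Let $F_j$ minimize
$$P_{\phi_j}(G)-\int_Gg_j\,dx,\qquad g_j=\lambda-4m(\rho-R_j),$$
among sets with $\frac12W\subset G\subset2W$.

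For large $j$, within $2W\setminus\frac12W$, we have $g_j<m/\rho_j$ where $\rho_j\ge1+3\sigma$, and $g_j>m/\rho_j$ where $\rho_j\le1-3\sigma$. Calibrating with $x/\rho_j$ gives
$$(1-3\sigma)W_j\subset F_j\subset(1+3\sigma)W_j .$$
So the constraints are inactive, and $F_j$ is an almost-minimizer with mean curvature $g_j$.

Along a subsequence, $F_j$ converges in volume and perimeter to a minimizer $F$, under the same constraints, of
$$I(G)=P(G)-\int_G\big(\lambda-4m(\rho-R)\big)\,dx=\Phi(G)+\int_G\Big[\Big(4m-\frac\lambda\rho\Big)(\rho-R)+\frac{R\hat e}\rho\Big]dx .$$

Let $D=\int_{F\Delta S}|\rho-R|\,dx$. On each ray, the squared length of $F\Delta S$ is controlled by that ray's contribution to $D$. So $I(F)\le I(S)$ implies
$$cD\le\Phi(S)-\Phi(F)+C\varepsilon\sqrt D .$$
Since $(1-6\sigma)S\subset F$, (4.5) and (4.6) give $\Phi(S)-\Phi(F)\le C\sigma\mathcal A$. Thus
$$D\lesssim\mathcal B,\qquad|F\Delta E|\lesssim\sqrt{\mathcal B},\qquad Q(F)\lesssim\|h\|_2^2+D\lesssim\mathcal A .$$

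Next, $I(F)\le I(W)$ and (4.6) give
$$P(F)-P(W)-m(|F|-|W|)\le C\mathcal A .\tag{4.7}$$
Hence $\mathcal E(F)\lesssim\mathcal A$ by (4.1).

For $T=R_j$ or $T=1$, apply the divergence theorem to the field $(\rho-T)^2\xi$, which vanishes on $\{\rho=T\}$. This gives
$$\int_{\partial^*F_j}(\rho-T)^2\,dP\lesssim\sigma^2\mathcal E(F_j)+\int_{F_j\Delta\{\rho\le T\}}|\rho-T|\,dx .$$
Also $x\cdot\nu-\phi(\nu)=(\rho-1)\,\xi\cdot\nu-(\phi(\nu)-\xi\cdot\nu)$. For large $j$ we conclude that
$$\int_{\partial^*F_j}(g_j-\lambda)^2\lesssim\mathcal B,\qquad\int_{\partial^*F_j}\big(x\cdot\nu-\phi_j(\nu)\big)^2\lesssim\mathcal A .\tag{4.8}$$

### 4.4 Improving the asymmetry

Fix $j$ so large that all errors caused by replacing $F,W,\phi$ with $F_j,W_j,\phi_j$ are at most $\mathcal B$. In this subsection we write $F,W,P$ for $F_j,W_j,P_{\phi_j}$. Put $\beta=\sqrt{\mathcal A\mathcal B}$, so that $\mathcal B\lesssim\beta\lesssim\mathcal A$.

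Define $r_F$ by $|F|=|r_FW|$. Then $r_F=1+O(\sqrt{\mathcal B})$. By (4.7) and Wulff's inequality,
$$P(F)=P(r_FW)+O(\mathcal A).$$

Let $m/r$ be the mean of $g_j$ with respect to $dP$ on $\partial^*F$. Variation by dilations gives
$$mP(F)-\frac{mn}r|F|=\int_{\partial^*F}\Big(g_j-\frac mr\Big)\big(x\cdot\nu-\phi_j(\nu)\big).$$
By (4.8), the right side is $O(\beta)$. Hence
$$\frac{rP(F)}n=|F|+O(\beta),\qquad r=r_F+O(\mathcal A).$$

Fix $s\in(0,\frac12)$, and assume that $\sigma$ is small depending on $s$. Put $t=(1-s)r$ and $F^u=\{d>u\}$, with $d$ as in Lemma 2.3. Since $\phi_j(-\nabla d)=1$ almost everywhere in $F$, the coarea formula, (2.5) and lower semicontinuity give, for $0\le u\le t$,
$$P(F^u)\le\int_{\partial^*F}\Big(1-\frac{ug_j}m\Big)^m dP\le\Big(1-\frac ur\Big)^mP(F)+C\mathcal B .$$
In the last step we expanded about $g_j=m/r$. The linear term has mean zero, and (4.8) bounds the rest. Integrating in $u$, we obtain
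$$|F^t|\ge s^n|F|-C\beta,\qquad P(F^t)\le s^mP(F)+C\mathcal B .$$

Define $r'$ by $|F^t|=|r'W|$. These two bounds and Wulff's inequality imply
$$r'=sr_F+O_s(\mathcal A),\qquad\frac{P(F^t)}{P(r'W)}-1\le C\mathcal A+C_s\beta .$$
The constant in front of $\mathcal A$ in the second estimate does not depend on $s$.

The theorem of [FMP] states that, for every convex body $W$ and every set $G$ with $|G|=|r'W|$,
$$\min_x|G\Delta(x+r'W)|\le C(n)\,|G|\,\Big(\frac{P(G)}{P(r'W)}-1\Big)^{1/2}.$$
So there is an $x$ such that $K=F^t\cap(x+r'W)$ satisfies
$$(|K|/|W|)^{1/n}\ge r'-Cs\sqrt{\mathcal A}-C_s\sqrt\beta .$$

Now $K+tW\subset F\cap\big(x+(r'+t)W\big)$, and $r'+t=r_F+O_s(\mathcal A)$. The Brunn–Minkowski inequality therefore gives
$$|F\Delta(x+r_FW)|\le Cs\sqrt{\mathcal A}+C_s\big(\sqrt\beta+\mathcal A\big).$$

We return to $E$, using $|F\Delta E|\lesssim\sqrt{\mathcal B}$ and the minimality of $\alpha$. Since $\beta\le\varepsilon\sqrt{\mathcal A}+\sqrt\sigma\,\mathcal A$ and $\mathcal A\lesssim\sigma^2$, we get
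$$\alpha^2\le\big(Cs^2+C_s\sqrt\sigma\big)\mathcal A+C_s\,\varepsilon\sqrt{\mathcal A}.$$
By (4.6) and Lemma 4.1,
$$\mathcal A\le C\Big[l_0+\sigma+l_0^{-m}\big(s^2+C_s\sqrt\sigma\big)\Big]\mathcal A+C_sl_0^{-m}\varepsilon\sqrt{\mathcal A}+C\varepsilon^2 .$$
Choose first $l_0$, then $s$, then $\sigma$, so that the coefficient of $\mathcal A$ on the right is at most $\frac12$. Then $\mathcal A\lesssim\varepsilon^2$. Since $\delta+\alpha^2\lesssim\mathcal A$, Theorem 3 follows. ∎

## 5. Proof of Theorem 1

Constants may now depend on $n,\phi,\psi,v$ and $P(E_0)$, and $\tau$ is small. For $k\ge1$ we write $E_k$ for the closed normalized representative of $E_k^\tau$. Put
$$f_k=\frac{\operatorname{sd}_{E_{k-1}}}\tau,\qquad\varepsilon_k^2=\int_{\partial^*E_k}f_k^2,\qquad J_k=P(E_k)+\frac{\big||E_k|-v\big|}{\sqrt\tau},$$
and $J^\tau(t)=J_{\lfloor t/\tau\rfloor}$. Comparison with $E_{k-1}$ gives
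$$J_k+\int_{E_k\Delta E_{k-1}}|f_k|\,dx\le J_{k-1}.$$

We use the standard estimates for the scheme; see [MSS], [KK, Appendix B] and [Kim, §4.2]. Their proofs use only that $\phi$ and $\psi$ are comparable to the Euclidean norm. The sets $E_k$ are bounded almost-minimizers with uniform density estimates at scales up to $\sqrt\tau$, and
$$|\operatorname{sd}_{E_{k-1}}|\le C\sqrt\tau\quad\text{on }(E_k\Delta E_{k-1})\cup\partial E_k,\tag{5.1}$$
$$\tau\varepsilon_k^2\le C(J_{k-1}-J_k),\tag{5.2}$$
$$|E_k\Delta E_l|^2\le C(l-k)\tau\,(J_k-J_l)\qquad(1\le k<l).\tag{5.3}$$
The last estimate comes from the usual bound
$$|E_{i+1}\Delta E_i|\le C\big(aP(E_i)+a^{-1}\tau(J_i-J_{i+1})\big),\qquad a\le c\sqrt\tau,$$
by summing over $i$ and optimizing in $a$.

### 5.1 One time step

**Lemma 5.1.** There is a constant $\lambda_k$ such that $\lambda_k-f_k$ is a curvature of $E_k$, and $|\lambda_k|\le C(1+\varepsilon_k)$. If $|E_k|\ne v$, then $J_{k-1}-J_k\ge c>0$.

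*Proof.* Drop the index $k$ and define
$$\lambda=\frac{mP(E)+\int_E\operatorname{div}(xf)\,dx}{n|E|}.\tag{5.4}$$
Let $G\Delta E$ lie within $s$ of $\partial E$. Then $a=|G\Delta E|$ tends to $0$ with $s$. In proving (1.2) we may assume $P(G)\le P(E)+O(a)$, where constants may depend on $E$ and $\tau$.

Let $\kappa=(|E|/|G|)^{1/n}$ and compare $E$ with $\kappa G$ in (1.1). This first gives $P(G)=P(E)+O(a)$, and then
$$P(E)+\int_Ef\,dx\le P(G)+\int_Gf\,dx+(\kappa-1)\,n\lambda|E|+o(a).$$
Since $(\kappa-1)n|E|=|E|-|G|+O(a^2)$, this is (1.2).

Next let $\vartheta$ be an even mollifier at a fixed small scale, and let $X=-\nabla(\chi_E*\vartheta*\vartheta)$. Then $\|X\|_{C^1}\le C$. Since $|E|\ge v/2$ and $P(E)\le P(E_0)$, we have $\|\chi_E*\vartheta\|_2\ge c$. Nash's inequality gives
$$\int_E\operatorname{div}X\,dx=\|\nabla(\chi_E*\vartheta)\|_2^2\ge c .$$
So (2.1) yields $|\lambda|\le C(1+\varepsilon_k)$.

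If $|E|\neq v$, differentiating (1.1) along dilations gives $|\lambda|=\tau^{-1/2}$. Then $\tau\varepsilon_k^2\ge c$, and (5.2) applies. ∎

**Lemma 5.2.** Let $d_k(y)=\inf_{x\notin E_k}\rho(x-y)$. Then
$$d_k^2-d_{k-1}^2\ge-C\tau\big(1+|\lambda_k|d_k\big)\quad\text{on }\mathbb R^n.\tag{5.5}$$
For all $K\ge1$, $r>0$ and $x_0\in\mathbb R^n$,
$$\big|B_r(x_0)\cap\{0<d_k\le r,\ d_k^2-d_{k-1}^2<K\tau\}\big|\le C\big(K+r|\lambda_k|\big)^m\,r\operatorname{Per}\big(E_k;B_{Cr}(x_0)\big).\tag{5.6}$$
Both statements also hold for the exterior distances $\inf_{x\in E_k}\rho(y-x)$.

*Proof.* Keep $\tau$ and $k$ fixed. After adding $\int_G\operatorname{sd}_{E_k}$ to (1.1), the set $E_k$ is the unique minimizer. Let $F_j$ minimize this modified functional with $\phi$ replaced by elliptic anisotropies $\phi_j\to\phi$.

The sets $F_j$ are uniformly bounded uniform almost-minimizers. They converge to $E_k$ in volume and perimeter, and their boundaries converge in the Hausdorff distance. Their mean curvatures are
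$$H^j=\lambda^j-f_k-\operatorname{sd}_{E_k}.$$
Variation by dilations expresses $\lambda^j$ as in (5.4). Since $\operatorname{sd}_{E_k}$ vanishes on $\partial E_k$, it follows that $\lambda^j\to\lambda_k$.

If $d_k(y)=0$, then (5.5) at $y$ follows from (5.1). So let $d=d_k(y)>0$. Take points $x_j\in\partial F_j$ nearest to $y$ in the sense of Lemma 2.3, and let $x$ be any limit point. Then $x\in\partial E_k$ and $\rho(x-y)=d$.

Put $s=\operatorname{sd}_{E_{k-1}}(x)$, so that $|s|\le C\sqrt\tau$. Along the subsequence, $H^j(x_j)\to\lambda_k-s/\tau$. Lemma 2.3 therefore gives
$$-sd\le\tau(m+|\lambda_k|d).$$

* If $s\le0$, then $d_{k-1}(y)\le d+C|s|$. Squaring gives (5.5).
* If $s>0$, then $B_{cs}(x)$ is disjoint from $E_{k-1}$. So $d_{k-1}(y)\le(d-cs)_+$, and $d^2-d_{k-1}(y)^2\ge d\min(d,cs)\ge0$.

This proves (5.5).

Suppose now that $y$ belongs to the set in (5.6). If $s>0$, then either $csd<K\tau$ or $d<\sqrt{K\tau}$. Since $|s|\le C\sqrt\tau$, we have $sd\le CK\tau$ in every case. So, for all large $j$, the point $y$ lies on a normal ray of $F_j$ that starts in $B_{Cr}(x_0)$, at a parameter $t\le2r$ with
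$$1-\frac{tH^j}m\le C(K+r|\lambda_k|).$$
Estimate (5.6) now follows from (2.5), Fatou's lemma and the convergence of the perimeter measures.

For exterior distances, apply the same argument to the complements, with $\phi(-\cdot)$ in place of $\phi$. ∎

**Existence.** By Lemma 5.1 and (5.2), $\sum_{k\tau\le t}\tau|\lambda_k|\le C(1+t)$. Let $y\in E^\tau(t)$, and let $M$ be the largest exterior distance of $y$ at the earlier steps. Summing (5.5) backwards gives
$$M^2\le Ct+C(1+t)M .$$
So $E^\tau(t)$ lies within $C(1+t)$ of $E_0$. The perimeter bound and (5.3) now give flat flows by compactness. By (5.3), the convergence that defines any flat flow is locally uniform in $t>0$.

### 5.2 Small holes and small components disappear

**Lemma 5.3.** There are $\Lambda,\eta>0$ with the following property. Let $0<r\le1$, $\tau\le\eta r^2$, $t\ge1$, and $J^\tau(t-r^2)-J^\tau(t)\le r^2$. Suppose that at least half of the steps $k$ with $t-r^2<k\tau\le t$ satisfy
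$$r\operatorname{Per}(E_k;B_{\Lambda r}(x))+|B_r(x)\setminus E_k|\le\eta r^n .$$
Then $x\in\operatorname{int}E^\tau(t)$. If the hypothesis holds with $|B_r(x)\cap E_k|$ in place of $|B_r(x)\setminus E_k|$, then $x\notin E^\tau(t)$.

*Proof.* All sums run over this window of steps. By Lemma 5.1 and (5.2), $\sum\tau|\lambda_k|\le Cr^2$.

Suppose $x\notin\operatorname{int}E^\tau(t)$. Then $d_k\le Cr$ on $B_r(x)$ at the last step. Summing (5.5) backwards gives $d_k\le C_1r$ on $B_r(x)$ throughout the window. By (5.5) again, the negative parts of the increments $d_k^2-d_{k-1}^2$ sum to at most $Cr^2$. Hence
$$\sum(d_k^2-d_{k-1}^2)_+\le C_2r^2\quad\text{on }B_r(x).\tag{5.7}$$

At least a quarter of the steps satisfy both the hypothesis and $|\lambda_k|\le C$. At these steps apply (5.6) with radius $C_1r$; this fixes $\Lambda$. If $\eta$ is small depending on $K$, we get $d_k^2-d_{k-1}^2\ge K\tau$ on half of $B_r(x)$. Integrating (5.7) over $B_r(x)$ then gives $K\le16C_2$. Choosing $K$ larger yields a contradiction.

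The second statement follows in the same way from the exterior distances. ∎

We also need a stability property of configurations.

**(S)** For fixed $N$, if two $N$-configurations are close in $L^1$, then their centres are close after relabelling.

This follows by compactness. Indeed, $\chi_U=\chi_{r_NW}*\sum_i\delta_{x_i}$ almost everywhere, and convolution with $\chi_{r_NW}$ is injective on compactly supported measures.

**Lemma 5.4.** For every $\sigma>0$ there is $\eta>0$ with the following property. If $\tau\le\eta$, $t\ge2$ and $J^\tau(t-1)-J^\tau(t)\le\eta$, then $|E^\tau(t)|=v$. Moreover, for some $N$, the set $E^\tau(t)$ is $\sigma$-close to an $N$-configuration and $|J^\tau(t)-P_N|\le\sigma$.

*Proof.* Consider any sequence of such discrete flows and times, with $\eta\to0$. By Lemma 5.1, all sets in the window $(t-1,t]$ eventually have volume $v$. By (5.3), they are mutually $o(1)$-close in $L^1$.

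Call a step *good* if $\varepsilon_k^2\le\sqrt\eta$. By (5.2), the other steps have total duration $O(\sqrt\eta)$. Theorem 2 applies to every sequence of good steps. So we can attach to each good step a configuration $U_k$, with a bounded number $N(k)$ of shapes, such that the conclusions of Theorem 2 hold uniformly. The unions $U_k$ within a window are $o(1)$-close in $L^1$, and hence in the Hausdorff distance.

Apply the second statement of Lemma 5.3, with arbitrarily small fixed $r$, at points away from these unions. Its hypothesis holds by (1.3). It follows that, in the second half of the window, each good set $E_k$ lies within distance $o(1)$ of $U_k$.

Such a set is covered by boundedly many unit balls. So (1.3) gives $P(E_k)=P_{N(k)}+o(1)$. The energy varies by at most $\eta$ in the window. Hence $N(k)$ takes a single value $N$ on these steps, and $J^\tau(t)=P_N+o(1)$.

By (S), the centres of these configurations agree up to $o(1)$. Both statements of Lemma 5.3 now apply at time $t$, at all points a fixed distance away from $\Sigma(U_k)$. This gives $\sigma$-closeness. ∎

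### 5.3 Convergence

Let $E(t)$ be a flat flow. By Helly's theorem we may assume that $J^{\tau_j}(t)\to J(t)$ for every $t$. The function $J$ is nonnegative and nonincreasing, so $J(t-1)-J(t)\to0$.

**Proof of (a).** Given $\sigma>0$, Lemma 5.4 applies for every large $t$ and all $j\ge j(t)$. The numbers $P_N$ are distinct and tend to infinity. So $J(t)$ decreases to $P_N$ for a single $N$, and $P_N\le P(E_0)$.

For fixed $t$, the centres given by Lemma 5.4 stay bounded as $j\to\infty$. Passing to the limit shows that $E(t)$ is $\sigma$-close to an $N$-configuration. This proves (a).

**Proof of (b).** There are $a>0$ and arbitrarily large times $t_0$ at which $U(t_0)$ has separation at least $2a$. By (S), there is $\kappa>0$, independent of $t_0$, such that every $N$-configuration within $2\kappa$ of $U(t_0)$ in $L^1$ has separation at least $a$.

Take such a time $t_0$ large, with $|E(t_0)\Delta U(t_0)|\le\kappa/4$. Let $T>t_0$ be such that
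$$|E(t)\Delta U(t_0)|\le\kappa\quad\text{on }[t_0,T].$$
For large $j$, Lemma 5.4 applies throughout $[t_0,T]$. It gives configurations of separation at least $a$, and $\sigma$ is as small as we wish if $t_0$ is large.

Each $E_k$ in this range then splits into $N$ pieces $E_k^i$ at positive distance from each other. Each piece has curvature $\lambda_k-f_k$. Define $s_i$ by $|E_k^i|=|s_iW|$. After translating and rescaling, Theorem 3 applies to each piece and gives
$$P(E_k^i)-P(s_iW)\le C\varepsilon_k^2 .$$
Since $\sum_is_i^n=Nr_N^n$, concavity gives $\sum_iP(s_iW)\le P_N$. By (5.2),
$$J_k-P_N\le C\varepsilon_k^2\le\frac C\tau\,(J_{k-1}-J_k).$$

Iterating and letting $j\to\infty$, we obtain
$$0\le J(t)-P_N\le\big(J(t_0)-P_N\big)e^{-c(t-t_0)}\quad\text{on }[t_0,T].$$
Summing (5.3) over unit time intervals gives, for $t_0\le t\le t'\le T$,
$$|E(t)\Delta E(t')|\le C\big(J(t_0)-P_N\big)^{1/2}e^{-c(t-t_0)/2}.$$
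If $t_0$ is large, the right side is at most $\kappa/4$. So $|E(t)\Delta U(t_0)|\le\kappa/2$ on $[t_0,T]$, and by continuity $T$ can be taken arbitrarily large.

Thus $E(t)$ converges in $L^1$. By (a), the limit is an $N$-configuration $U_\infty$ of separation at least $a$. After decreasing $c$,
$$J(t)-P_N+|E(t)\Delta U_\infty|\le Ce^{-ct}.\tag{5.8}$$

It remains to upgrade (5.8). Let $\Xi$ be a compactly supported Lipschitz field with values in $W$ that equals $\xi(x-x_i)$ near the boundary of the $i$-th shape of $U_\infty$. For every set $G$ of finite perimeter,
$$0\le\int_{\partial^*G}\big(\phi(\nu)-\Xi\cdot\nu\big)\le P(G)-P_N+C|G\Delta U_\infty| .\tag{5.9}$$
Together with $P(E(t))\le J(t)$ and (5.8), this gives $|P(E(t))-P_N|\le Ce^{-ct}$.

Now suppose that $r\le1$ and that $B_{2\Lambda r}(x)$ is disjoint from $\partial U_\infty$. Let $\zeta$ be a cutoff between $B_{\Lambda r}(x)$ and this ball. Since $\int_{U_\infty}\operatorname{div}(\zeta\Xi)\,dx=0$, (5.9) and the divergence theorem give
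$$P(G;B_{\Lambda r}(x))\le P(G)-P_N+\frac Cr|G\Delta U_\infty| .$$

Take $r=e^{-ct/(n+1)}$, with $c$ as in (5.8). For large $t$, and then large $j$, this estimate and (5.8) verify the hypotheses of Lemma 5.3 at every such $x$ and for every step of the window. So $E^{\tau_j}(t)$ is $Cr$-close to $U_\infty$. Letting $j\to\infty$ completes the proof. ∎
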